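\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem{open}{Open problem}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\PIP}{\operatorname{PIP}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\Qp}{Q^{\parallel}}
\newcommand{\Rpub}{R^{\parallel}_{\mathrm{pub}}}
\newcommand{\Rpriv}{R^{\parallel}_{\mathrm{priv}}}
\newcommand{\one}{\mathbf 1}
\newcommand{\ket}[1]{|#1\rangle}
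\newcommand{\bra}[1]{\langle #1|}
\newcommand{\step}[1]{\par\smallskip\noindent{\bf #1}}

\title{The Price of Shared Randomness in\\ Quantum Multiparty Simultaneous Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-player Simultaneous Message Passing (SMP) model with $n$-bit inputs, private coins can replace public coins at the price of a factor of about $n^{1-1/k}$ in message length. We prove that quantum messages cannot improve this exponent, for any number of players, even for a total Boolean function.

We introduce Polynomial Inner Product, a total function with a classical public-coin protocol using $O(\log n)$ bits per player. For every $k\ge2$, its bounded-error quantum complexity without shared randomness or entanglement is $\Theta(n^{1-1/k}(\log n)^{1/k})$, and a classical private-coin protocol attains this bound. The constants do not depend on $k$. The gap is thus $O(\log n)$ bits versus $\Theta(\sqrt{n\log n})$ qubits for two players, and $O(\log n)$ bits versus $\Theta(n)$ qubits for $\log n$ players. The main step replaces an arbitrary $m$-qubit message, on the hard inputs, by a classical message of $O(m+\log n)$ bits.

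We also show that logarithmic public-coin cost is necessary for this exponent. For fixed $k$, every $c$-bit public-coin protocol for a Boolean function can be simulated with $2^{O(c)}n^{1-1/\lceil k/2\rceil}\log n$ qubits per player. Finally, for fixed $k$ and error $\varepsilon\in(0,2^{-k})$, we determine the quantum complexity of Multiparty Index Coordination to be $\Theta(n^{1-1/k})$.
\end{abstract}

\section{Introduction}

Players who cannot talk to one another can use a public coin to agree on a random test of their inputs. Without the coin, they have to send enough data for their independent choices to meet. We ask how much of this cost quantum messages can save.

In the SMP model~\cite{yao79}, each of $k$ players holds an $n$-bit input and sends one message to a referee, who announces the answer. The cost is the length of the longest message. There is a generic classical way to remove a public coin. One reduces the coin to $O(kn)$ possible values~\cite{newman91} and arranges them in a $k$-dimensional grid. Player $j$ then sends the messages for all values in a random hyperplane orthogonal to axis $j$, and the $k$ hyperplanes meet in one uniformly random value. This is the idea of Ambainis~\cite{ambainis96}; see~\cite{mrv26} for the $k$-dimensional version. For fixed $k$, it turns a public-coin protocol of cost $c$ into a private-coin protocol of cost $O(c\,n^{1-1/k})$.

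Quantum messages sometimes do much better. Fingerprinting solves two-player Equality with $O(\log n)$ qubits~\cite{bcww01}, and Yao~\cite{yao03} simulates every two-player public-coin protocol of cost $c$ with $2^{O(c)}\log n$ qubits. In the other direction, Gavinsky, Kempe, Regev, and de Wolf~\cite{gkrw06} gave a two-player relation with public-coin cost $O(\log n)$ that needs $\Omega(n^{1/3})$ qubits, and raised the same question for Boolean functions. Gavinsky, Ito, and Wang~\cite{giw13} proved a lower bound of $\Omega(n^{1-2/k})$ for a promise function with $k\ge3$ players. Recently, Montealegre, Rapaport, and Valenzuela~\cite{mrv26} obtained a separation for a total function, $O(1)$ bits versus $\Omega(\sqrt n)$ qubits, using $\sqrt n$ players. They also proved a bounded-error lower bound of $\Omega(n^{(k-1)/(k+1)})$ for a $k$-player relation.

All these bounded-error lower bounds fall short of the exponent $1-1/k$, even though most of them use a promise or allow several correct answers.

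\begin{question}\label{q:exponent}
Can quantum messages always replace the public coin of an efficient protocol with a better exponent than private coins achieve? Can they do so at least for total Boolean functions?
\end{question}

\begin{question}\label{q:cost}
Does Yao's simulation of very short protocols have an analogue for more than two players?
\end{question}

\subsection{Our Contributions}

The answer to both parts of Question~\ref{q:exponent} is no, for every $k\ge2$. The answer to Question~\ref{q:cost} is yes.

\step{An optimal separation for a total Boolean function.}
In Polynomial Inner Product, denoted $\PIP_{k,n}$, the players hold additive shares of $17$ polynomials. The referee must decide whether the last polynomial is the inner product of the first eight with the next eight. There is no promise on the inputs.

\begin{theorem}[Main Theorem]\label{thm:main}
For all sufficiently large $n$ and all $k\ge2$,
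\[
 \Rpub(\PIP_{k,n})=O(\log n),
\]
whereas both $\Qp(\PIP_{k,n})$ and $\Rpriv(\PIP_{k,n})$ are
\[
 \Theta\bigl(n^{1-1/k}(\log n)^{1/k}\bigr).
\]
The implicit constants and the threshold on $n$ are absolute.
\end{theorem}

For fixed $k$, the grid simulation shows that no problem of public-coin cost $O(\log n)$ is harder by more than a logarithmic factor. The case $k=2$ answers the question of~\cite{gkrw06} with a total function and the optimal exponent. For $k\ge\log n$, quantum messages save only a constant factor over sending the whole input.

\step{A multiparty simulation.}
For fixed $k$, we simulate public-coin protocols of cost $c$ with $2^{O(c)}n^{1-1/\lceil k/2\rceil}\log n$ qubits (Theorem~\ref{thm:simulation}). Hence the public-coin cost in Theorem~\ref{thm:main} cannot be lowered to $o(\log n)$. It also follows that the bound of~\cite{giw13} is tight up to a logarithmic factor for every fixed even $k$.

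\step{Index Coordination.}
For the relation $\IC_{k,n}$ of~\cite{mrv26}, we prove the tight bound $\Theta(n^{1-1/k})$ for fixed error $\varepsilon\in(0,2^{-k})$, and a better exponent than $(k-1)/(k+1)$ for every error below $1/8$ (Theorem~\ref{thm:ic}). The proof uses a $k$-register bounded-error identification inequality, of the kind requested in~\cite{mrv26}.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}
\toprule
\textbf{Source}&\textbf{Type}&\textbf{Players}&\textbf{Public-Coin}&\textbf{Quantum}\\
\midrule
\cite{gkrw06}&Relation&$k=2$&$O(\log n)$&$\Omega(n^{1/3})$\\
\cite{giw13}&Promise function&$k\ge3$&$O(1)$&$\Omega(n^{1-2/k})$\\
\cite{mrv26}&Relation&$k\ge2$&$O(\log n)$&$\Omega(n^{(k-1)/(k+1)})$\\
\cite{mrv26}&Total function&$k\ge8$&$O(1)$&$\Omega(\min\{n/k,k\})$\\
\midrule
Theorem~\ref{thm:main}&Total function&$k\ge2$&$O(\log n)$&$\Theta(n^{1-1/k}(\log n)^{1/k})$\\
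\bottomrule
\end{tabular}
\caption{Bounded-error separations, measured by maximum message length.}
\end{table}

\step{Proof ideas.}
For a promise function one can pass from positive to negative inputs one coordinate at a time~\cite{giw13}. For a total function some single step must change the answer, so we analyze the messages directly. Fix the shares of the first eight polynomials, and call their sum $f$. Each player's remaining input then determines a polynomial $y_j$, and the task is to decide whether $\sum_jy_j=0$. No player knows $f$, and so no player knows $y_j$. The proof has three steps.

\begin{enumerate}
\item \textbf{From qubits to bits.} By the minimax theorem, it suffices to find a good classical message against one fixed test. Averaging over $f$ makes the test nearly constant on any residue class of the input, up to small terms that depend on finer residue classes. A recursion over residue classes then yields a short list of states that, on average over inputs, contains a nearly optimal message.
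\item \textbf{From bits to residues.} A classical message can be approximated by one that only reveals $y_j$ modulo a polynomial of low degree. This step follows the density-restoring method of classical lifting theorems.
\item \textbf{Failure to coordinate.} Such messages help only when all $k$ moduli have a common factor. We construct negative inputs that satisfy the identity modulo all popular factors. The remaining factors are rarely chosen by everyone.
\end{enumerate}

Section~\ref{sec:related} discusses earlier work and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:total} proves Theorem~\ref{thm:main}. Sections~\ref{sec:simulation} and~\ref{sec:ic} contain the other two results and are independent of it.

\section{Related Work}\label{sec:related}

\step{Public versus Private Coins.}
Two-player Equality needs $\Omega(\sqrt n)$ bits with private coins~\cite{ns96,bk97}. Fischer, Oshman, and Zwick~\cite{foz16} extended the underlying square-root lower bound to many players. Yao's quantum simulation was improved to $O(2^{2c}\log n)$ qubits in~\cite{gkw04,gs05}. Our multiparty simulation uses states close to the vacuum, as in the coherent-state fingerprints of Arrazola and L\"utkenhaus~\cite{al14}.

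\step{Total Functions from Polynomial Identities.}
Checking a product of additively shared polynomials at a random point is the basic test in the fully linear PCPs of Boneh et al.~\cite{bbcgi19}. Gavinsky~\cite{gavinsky26} and Le Gall~\cite{legall26} used such certificates to obtain total functions with an exponential quantum advantage in interactive communication. Here the identity itself is the hard problem, and the separation goes in the opposite direction.

\step{Lifting and Quantum Advice.}
Our second step adapts the junta approximations of G\"o\"os et al.~\cite{glmwz16} and the density-restoring partitions of G\"o\"os, Pitassi, and Watson~\cite{gpw17}. Those arguments concern classical messages and independent coordinates, while the values of a polynomial have only limited independence. Our first step builds on two earlier ideas. One is to approximate a matrix-valued function by a simpler one against a given test, as in Lee, Raghavendra, and Steurer~\cite{lrs15}. The other is to remove quantum advice by applying a test repeatedly to a fixed state~\cite{cglq20,liu23}. The proofs below do not use the results of these papers.

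\section{Preliminaries}\label{sec:prelim}

Logarithms are in base two. Expectations and probabilities over finite sets are uniform unless stated otherwise.

\subsection{Communication Models}

We write $\Rpub$, $\Rpriv$, and $\Qp$ for the least maximum message length of an SMP protocol with worst-case error at most $1/3$. They refer, respectively, to classical messages with a coin shared by the players, classical messages with private coins, and quantum messages with no shared randomness or entanglement. In the last model each player sends a density operator that depends on the local input, and the referee measures their tensor product. Thus $\Qp\le\Rpriv$.

For an operator $A$, $\|A\|$ is the operator norm and $\|A\|_1$ is the sum of the singular values. An \emph{effect} is an operator $\Lambda$ with $0\preceq\Lambda\preceq I$. See~\cite{watrous18} for the standard facts on quantum information that we use.

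\subsection{Binary Forms}

Let $q\ge16$ be a power of two and put $d=q/8$. Let $\chi:\F_q\to\{\pm1\}$ be a nontrivial additive character. We write $\cP_i$ for the $(i+1)$-dimensional space of homogeneous polynomials of degree $i$ in $\F_q[s,t]$.

A \emph{divisor} is a nonzero homogeneous polynomial, taken up to a scalar; we fix one representative of each. There are at most $2q^j$ divisors of degree $j$, and divisors factor uniquely into irreducible ones. A \emph{coset modulo $D$} in $\cP_N$ is a coset of $D\cP_{N-\deg D}$, a subspace of codimension $\deg D$.

For $0\le r\le d$ and a linear functional $a$ on $\cP_{2d-r}$, let $\rk(a)$ be the rank of the bilinear form $(u,v)\mapsto a(uv)$ on $\cP_d\times\cP_{d-r}$. It is zero only for $a=0$. The next lemma collects classical facts. Part (i) goes back to Sylvester (see~\cite{ik99}). Appendix~\ref{app:forms} contains a proof.

\begin{lemma}[Facts about Binary Forms]\label{lem:forms}
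\leavevmode
\begin{enumerate}
\item[(i)] If $\rk(a)=j\le d-r$, then $a$ vanishes on $E\cP_{2d-r-j}$ for some divisor $E$ of degree $j$.
\item[(ii)] If $r\le d/2$ and $j\ge1$, then at most $q^{3j}$ functionals on $\cP_{2d-r}$ have rank $j$.
\item[(iii)] If the divisors $D_1,\dots,D_k$ have no common factor and each has degree at most $N/2$, then $\sum_jD_j\cP_{N-\deg D_j}=\cP_N$.
\end{enumerate}
\end{lemma}

\section{An Optimal Separation for a Total Boolean Function}\label{sec:total}

For $8$-tuples of forms $f$ and $g$, write $\langle f,g\rangle=\sum_{i=1}^8f^{(i)}g^{(i)}$.

\begin{definition}[Problem $\PIP_{k,n}$]
Let $q$ be the largest power of two such that $(18d+17)\log q\le n$, where $d=q/8$. Player $P_j$ reads the first $(18d+17)\log q$ input bits as a triple $(f_j,g_j,h_j)\in\cP_d^8\times\cP_d^8\times\cP_{2d}$ and ignores the rest. The value of the function is $1$ if
\begin{equation}\label{eq:identity}
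 \sum_{j=1}^kh_j=\Bigl\langle\sum_{j=1}^kf_j,\ \sum_{j=1}^kg_j\Bigr\rangle,
\end{equation}
and $0$ otherwise.
\end{definition}

Since $n=\Theta(q\log q)$, we have $n^{1-1/k}(\log n)^{1/k}=\Theta(q^{1-1/k}\log q)$ uniformly in $k$.

\subsection{Classical Upper Bounds}

\begin{proposition}\label{prop:upper}
$\Rpub(\PIP_{k,n})\le17\log q$ and $\Rpriv(\PIP_{k,n})=O(q^{1-1/k}\log q)$.
\end{proposition}
\begin{proof}
The public coin selects $z\in\F_q$. Each player sends the values of its $17$ forms at $(z,1)$, and the referee checks~\eqref{eq:identity} at that point. A false identity holds for at most $2d=q/4$ values of $z$.

With private coins, split the $\log q$ bits of $z$ into $k$ blocks of nearly equal, possibly zero, length. Player $P_j$ picks a random value for block $j$ and sends it, together with the evaluations at the at most $2q^{1-1/k}$ points having that value. Exactly one point is covered by all players, and it is uniform.
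\end{proof}

\subsection{Replacing Qubits by Bits}

This subsection and the next concern one player, whose share $f_j$ is fixed. Put
\[
 \cX_r=\cP_{d-r}^8\times\cP_{2d-r},\qquad \cX=\cX_0,\qquad
 Y_f(g,h)=h-\langle f,g\rangle\quad(f\in\cP_d^8).
\]
The linear map $Y_f$ sends $\cX_r$ onto $\cP_{2d-r}$, and $Y_f(Dx)=D\,Y_f(x)$. For a divisor $D$ of degree $r\le d$, a \emph{cell modulo $D$} is a coset of $D\cX_r$ in $\cX$, and its \emph{degree} is $r$. There are $q^{9r}$ cells modulo $D$. Each is a disjoint union of cells modulo $DE$, whenever $\deg DE\le d$.

An \emph{$m$-qubit encoding} is a map $\rho$ from $\cX$ to density operators on $\mathbb C^{2^m}$, where $m\ge1$. Its conditional averages are
\[
 \rho[f,y]=\E_x\bigl[\rho(x)\mid Y_f(x)=y\bigr]=\E_g\,\rho\bigl(g,\ y+\langle f,g\rangle\bigr).
\]
A \emph{test} is a family of Hermitian operators $H_f(y)$ on $\mathbb C^{2^m}$ of norm at most one, indexed by $f\in\cP_d^8$ and $y\in\cP_{2d}$. We put $H(x)=\E_fH_f(Y_f(x))$. Since $Y_f(x)$ is uniform for each $f$,
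\begin{equation}\label{eq:pairing}
 \E_{f,y}\Tr\bigl(H_f(y)\rho[f,y]\bigr)=\E_x\Tr\bigl(H(x)\rho(x)\bigr).
\end{equation}
For a cell $C$, let $H_C=\E_{x\in C}H(x)$. For a vector-valued function $\varphi$ on $C$, let $\|\varphi\|_C^2=\E_{x\in C}\|\varphi(x)\|^2$.

\begin{lemma}[Expansion on a Cell]\label{lem:expansion}
Let $H$ be a test, $C$ a cell modulo $D$ of degree $r\le w\le d$, and $v$ a unit vector. Then, on $C$,
\[
 (H(x)-H_C)v=\sum_{E:\ 1\le\deg E\le w-r}\varphi_E(x)+\varphi_\infty(x),
\]
where $E$ ranges over divisors, $\varphi_E$ is constant on cells modulo $DE$, and
\[
 \|\varphi_E\|_C\le q^{-4\deg E},\qquad \|\varphi_\infty\|_C\le q^{-4(w+1-r)}.
\]
\end{lemma}
\begin{proof}
Write the points of $C$ as $x=x_0+Dx'$ with $x'=(g',h')\in\cX_r$. For each $f$, take the Fourier expansion on $\cP_{2d-r}$
\[
 H_f\bigl(Y_f(x_0)+Dy'\bigr)v=\sum_a\chi(a(y'))\,v_{f,a}.
\]
Parseval's identity gives $\sum_a\|v_{f,a}\|^2\le1$. Substituting $y'=Y_f(x')$ and averaging over $f$, we get $H(x)v=\sum_au_a(x')$, where
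\[
 u_a(x')=\E_f\,\chi\bigl(a(Y_f(x'))\bigr)v_{f,a}
 =\chi(a(h'))\ \E_f\,\chi\bigl(a(\langle f,g'\rangle)\bigr)v_{f,a}.
\]
Different $u_a$ involve different characters of $h'$. They are therefore orthogonal, and $u_0=H_Cv$.

Let $j=\rk(a)$ and $K=\{u\in\cP_d:a(u\cP_{d-r})=0\}$, a subspace of codimension $j$. Expanding the square and averaging over $g'$ gives
\[
 \|u_a\|_C^2=\E_{f,\tilde f}\,\one[f-\tilde f\in K^8]\,\langle v_{f,a},v_{\tilde f,a}\rangle
 \le q^{-8j}\,\E_f\|v_{f,a}\|^2,
\]
where we used $2|\langle b,b'\rangle|\le\|b\|^2+\|b'\|^2$.

For each $a$ with $1\le j\le w-r$, choose a divisor $E(a)$ as in Lemma~\ref{lem:forms}(i). Then $u_a$ is invariant under translating $x'$ by $E(a)\cX_{r+j}$. Let $\varphi_E$ be the sum of the $u_a$ with $E(a)=E$, and let $\varphi_\infty$ be the sum of those with $\rk(a)>w-r$. The norm bounds follow from orthogonality and $\sum_a\|v_{f,a}\|^2\le1$.
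\end{proof}

The best message against a test is a top eigenvector of $H(x)$. We now show that a short list of vectors, chosen before $x$ is known, does almost as well.

\begin{lemma}[Short Lists Suffice]\label{lem:list}
Let $H$ be a test and suppose $w=\lceil m/\log q\rceil\le d$. For each cell $C$ of degree at most $w$, let $v_C$ be a unit top eigenvector of $H_C$. Put $b(x)=\max_C\bra{v_C}H(x)\ket{v_C}$, where the maximum is over all these cells. Then
\[
 \E_x\bigl[\lambda_{\max}(H(x))-b(x)\bigr]\le3/q.
\]
\end{lemma}
\begin{proof}
Put $\epsilon=1/q$ and fix $\theta\in[-1,1]$. If $b(x)\le\theta$, let $\Pi(x)$ be the projector onto the eigenvectors of $H(x)$ with eigenvalue greater than $\theta+2\epsilon$. Otherwise let $\Pi(x)=0$. Define
\[
 N(C)=\max_{\|v\|=1}\|\Pi v\|_C,\qquad N_r=\max_{C\text{ of degree }r}N(C)\qquad(0\le r\le w).
\]
If a function $\varphi$ on $C$ is constant on the parts of a partition of $C$ into cells of degree $r'$, then $\|\Pi\varphi\|_C\le N_{r'}\|\varphi\|_C$. So Lemma~\ref{lem:expansion} gives, for \emph{every} test $G$, cell $C$ of degree $r\le w$, and unit vector $v$,
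\begin{equation}\label{eq:deeper}
 \|\Pi\,(G-G_C)v\|_C\le S_r:=\sum_{j=1}^{w-r}2q^{-3j}N_{r+j}+q^{-4(w+1-r)}.
\end{equation}
We claim that $\epsilon N(C)\le S_r$. Let $v$ attain $N(C)$, and let $\lambda_C=\lambda_{\max}(H_C)$.

\step{Cells with Small Top Eigenvalue.}
Suppose $\lambda_C\le\theta+\epsilon$. Then $0\preceq I+H_C\preceq(1+\theta+\epsilon)I$, so the constant vector $(I+H_C)v$ has norm at most $1+\theta+\epsilon$. As $\Pi(x)$ is a spectral projector of $H(x)$, we have $(1+\theta+2\epsilon)\|\Pi(x)v\|\le\|\Pi(x)(I+H(x))v\|$. Hence
\[
 (1+\theta+2\epsilon)N(C)\le\|\Pi(I+H_C)v\|_C+\|\Pi(H-H_C)v\|_C\le(1+\theta+\epsilon)N(C)+S_r.
\]

\step{Cells with Large Top Eigenvalue.}
Suppose $\lambda_C>\theta+\epsilon$. Consider the test $G_f(y)=\bra{v_C}H_f(y)\ket{v_C}\,I$, for which $G_C=\lambda_CI$. If $\Pi(x)\ne0$, then $\bra{v_C}H(x)\ket{v_C}\le b(x)\le\theta$, so $G(x)-G_C$ is a scalar of absolute value greater than $\epsilon$. Thus $\epsilon N(C)\le\|\Pi(G-G_C)v\|_C\le S_r$. This proves the claim.

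\step{Solving the Recursion.}
Downward induction on $r$ gives $N_r\le q^{r-w-1}$. Indeed, this bound for $N_{r+1},\dots,N_w$ yields
\[
 \epsilon N_r\le S_r\le q^{r-w-1}\Bigl(2\sum_{j\ge1}q^{-2j}+q^{-3}\Bigr)\le\epsilon\,q^{r-w-1}.
\]
The only cell of degree zero is $\cX$. Summing over an orthonormal basis and using $2^m\le q^w$, we obtain
\[
 \Pr_x\bigl[b(x)\le\theta<\lambda_{\max}(H(x))-2\epsilon\bigr]\le\E_x\Tr\Pi(x)\le2^mN_0^2\le q^{-2}.
\]
Integrating over $\theta\in[-1,1]$ gives $\E_x[\lambda_{\max}(H(x))-b(x)]\le2\epsilon+2q^{-2}\le3/q$.
\end{proof}

\begin{proposition}[Classical Simulation of a Quantum Message]\label{prop:dequantize}
Let $\rho$ be an $m$-qubit encoding with $w=\lceil m/\log q\rceil\le d$. There is a finite convex combination $\sigma$ of encodings, each taking at most $q^{11w}$ distinct values, such that
\[
 \E_{f,y}\bigl\|\rho[f,y]-\sigma[f,y]\bigr\|_1\le3/q.
\]
\end{proposition}
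\begin{proof}
The encodings with at most $q^{11w}$ values form a compact subset of a finite-dimensional space, so their convex hull $\mathcal K$ is compact. By trace-norm duality and~\eqref{eq:pairing}, the distance in the statement is the maximum over tests of $\E_x\Tr[H(x)(\rho(x)-\sigma(x))]$. Tests form a compact convex set. By the minimax theorem, it is enough to find, for each test, some $\sigma\in\mathcal K$ for which this quantity is at most $3/q$.

There are at most $\sum_{r\le w}2q^{10r}\le q^{11w}$ cells of degree at most $w$. Take $\sigma(x)=\ket{v_C}\bra{v_C}$ for a cell $C$ attaining $b(x)$. Since $\Tr[H(x)\rho(x)]\le\lambda_{\max}(H(x))$, Lemma~\ref{lem:list} completes the proof.
\end{proof}

\subsection{Replacing Bits by Residues}

\begin{definition}[Local Map]
A map $\lambda$ from $\cP_{2d}$ to positive semidefinite operators is \emph{$W$-local} if $\Tr\lambda(y)\le1$ for every $y$, and it can be written as a finite sum
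\[
 \lambda(y)=\sum_Tc_T\,\one[y\in A_T]\,\tau_T.
\]
Here $c_T\ge0$, $\tau_T$ is a density operator, and $A_T$ is a coset modulo a divisor $D_T$ of degree at most $W$. We call $T$ a \emph{label}.
\end{definition}

\begin{proposition}[Local Simulation]\label{prop:local}
Let $\rho$ be an $m$-qubit encoding and suppose $W=11\lceil m/\log q\rceil+1\le d/2$. There are $W$-local maps $\lambda_f$, one for each $f\in\cP_d^8$, such that
\[
 \E_{f,y}\bigl\|\rho[f,y]-\lambda_f(y)\bigr\|_1\le4q^{-1/2}.
\]
\end{proposition}
\begin{proof}
Convex combinations of $W$-local maps are $W$-local, and $3/q\le q^{-1/2}$. By Proposition~\ref{prop:dequantize}, it thus suffices to approximate, with error $3q^{-1/2}$, an encoding $\sigma$ that takes at most $q^{W-1}$ values.

\step{Partitioning the Inputs.}
Process each level set of $\sigma$ as follows. Let $S$ be its remaining part, and write $\delta(C)=|S\cap C|/|C|$. While $\delta(\cX)\ge q^{-W}$, choose a cell $C$ of degree $r\le W$ maximizing $\delta(C)q^{-r}$, and remove the \emph{piece} $T=S\cap C$ from $S$. The inputs lying in no piece form at most a $1/q$ fraction of $\cX$.

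Fix a piece $T$ with cell $C=x_0+D\cX_r$, and let $x=x_0+Dx'$ be uniform in $T$. Maximality has two consequences for a subset $B\subseteq C$.
\begin{itemize}
\item If $B$ is a union of cells modulo $DE$ and $\deg E=j\le W-r$, then $\Pr[x\in B]\le q^j|B|/|C|$.
\item For every $B$, we have $\Pr[x\in B]\le q^{W-r}|B|/|C|$, because $\delta(C)\ge q^{r-W}$.
\end{itemize}

\step{Uniformity on a Piece.}
For a functional $a$ on $\cP_{2d-r}$ of rank $j\ge1$, put $\beta_f(a)=\E_{x\in T}\,\chi(a(Y_f(x')))$. Let
\[
 V_a=\{(g',h')\in\cX_r:\ a(\langle f,g'\rangle)=0\text{ for all }f\},
\]
a subspace of codimension $8j$. If $j\le W-r$, it contains $E\cX_{r+j}$ for the divisor $E$ of Lemma~\ref{lem:forms}(i), and the first consequence applies to its cosets. If $j>W-r$, the second applies. In both cases $x'$ lies in any given coset of $V_a$ with probability at most $q^{-7j}$. With $\tilde x'$ an independent copy of $x'$, this gives
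\[
 \E_f\,\beta_f(a)^2\le\Pr[x'-\tilde x'\in V_a]\le q^{-7j}.
\]
Put $\eta_f(T)=\min\{1,\sum_{a\ne0}|\beta_f(a)|\}$. By Lemma~\ref{lem:forms}(ii),
\[
 \E_f\,\eta_f(T)\le\sum_{j\ge1}q^{3j}q^{-7j/2}\le2q^{-1/2}.
\]
Let $A_T=Y_f(x_0)+D\cP_{2d-r}$. By Fourier inversion, $Y_f(x)$ takes \emph{each} value in $A_T$ with probability at least $(1-\eta_f(T))/|A_T|$.

\step{Defining the Local Map.}
Now let $x$ be uniform in $\cX$. Bayes' rule gives
\[
 \Pr[x\in T\mid Y_f(x)=y]\ge c_T\,\one[y\in A_T],\qquad c_T:=(1-\eta_f(T))\,q^{r}\,\Pr[x\in T].
\]
Let $\tau_T$ be the value of $\sigma$ on $T$, and define $\lambda_f$ from these data. Then $\lambda_f(y)\preceq\sigma[f,y]$, so $\lambda_f$ is $W$-local. The average distance between the two is
\[
 1-\E_{f,y}\Tr\lambda_f(y)=1-\sum_T\Pr[x\in T]\,\bigl(1-\E_f\eta_f(T)\bigr)\le q^{-1}+2q^{-1/2}\le3q^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Local Messages Cannot Coordinate}

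Let $\mu$ be the uniform distribution on the tuples $(y_1,\dots,y_k)\in\cP_{2d}^k$ with sum zero.

\begin{lemma}[Hard Distribution]\label{lem:coordination}
Let $k\ge2$ and $1\le W\le d^{1-1/k}/100$, and let $\lambda_1,\dots,\lambda_k$ be $W$-local. There is a distribution $\nu$ on $\cP_{2d}^k$ with uniform marginals such that $\Pr_\nu[\sum_jy_j=0]\le1/q$ and, for every effect $\Lambda$,
\[
 \Tr\Bigl[\Lambda\Bigl(\E_\mu\bigotimes_j\lambda_j(y_j)-\E_\nu\bigotimes_j\lambda_j(y_j)\Bigr)\Bigr]
 \le\frac1{50}+\sum_j\E_y\bigl[1-\Tr\lambda_j(y)\bigr].
\]
\end{lemma}
\begin{proof}
Put $\gamma=100W/d$.

\step{Revealing the Popular Factors.}
We build a decision tree that examines a sample from $\mu$. At each node we have a divisor $\Delta$, initially $1$, and we know the coset $B_j$ of each $y_j$ modulo $\Delta$. Conditioned on the node, the sample is uniform among the zero-sum tuples in $B_1\times\dots\times B_k$. Since $k\ge2$, each $y_j$ is uniform in $B_j$.

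For a label $T$ of $\lambda_j$ and an irreducible divisor $\pi$, define
\[
 \omega_j(T)=c_T\Pr_{y\in B_j}[y\in A_T],\qquad D'_T=\frac{\lcm(\Delta,D_T)}{\Delta},\qquad
 p_j(\pi)=\sum_{T:\ \pi\mid D'_T}\omega_j(T).
\]
Note that $\sum_T\omega_j(T)\le1$. Let $p(\pi)=\frac1k\sum_jp_j(\pi)$. If $\deg\Delta>d$, the node is a \emph{bad leaf}. Otherwise, if $p(\pi)\le\gamma$ for all $\pi$, it is a \emph{good leaf}. Otherwise we choose $\pi$ with $p(\pi)>\gamma$, replace $\Delta$ by $\Delta\pi$, and reveal all $y_j$ modulo $\Delta\pi$. Such a $\pi$ has degree at most $W$, so $\deg\Delta\le d+W\le2d$ throughout.

The potential
\[
 \Phi=\frac1k\sum_j\sum_T\omega_j(T)\deg D'_T
\]
lies in $[0,W]$. In one step, each $\omega_j(T)$ is preserved in expectation, and $\deg D'_T$ drops by $\deg\pi$ exactly when $\pi\mid D'_T$. So $\Phi$ drops in expectation by $p(\pi)\deg\pi>\gamma\deg\pi$. The expected final degree of $\Delta$ is therefore at most $W/\gamma=d/100$, and we reach a bad leaf with probability at most $1/100$.

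\step{Constructing the Hard Distribution.}
To sample from $\nu$, draw a leaf using $\mu$, and then draw the $y_j$ independently and uniformly from their cosets $B_j$. The marginals are those of $\mu$, and hence uniform. Given the leaf, $\sum_jy_j$ is uniform in $\Delta\cP_N$, where $N=2d-\deg\Delta$. So it vanishes with probability at most $1/q$. Given the leaf, $\mu$ is $\nu$ conditioned on the sum being zero.

\step{Comparing the Two Distributions.}
Fix a good leaf. Call a tuple of labels $(T_1,\dots,T_k)$ \emph{coprime} if $D'_{T_1},\dots,D'_{T_k}$ have no common factor. For a coprime tuple, we claim that the event
\[
 \mathcal E=\{y_j\in A_{T_j}\text{ for all }j\}
\]
has the same probability under $\mu$ and $\nu$, given the leaf. This is clear if some $A_{T_j}\cap B_j$ is empty. Otherwise each $A_{T_j}\cap B_j$ is a coset modulo $\Delta D'_{T_j}$. Since $N\ge d\ge2W$, Lemma~\ref{lem:forms}(iii) shows that under $\nu$ the sum $\sum_jy_j$ is still uniform in $\Delta\cP_N$ after conditioning on $\mathcal E$. So $\mathcal E$ is independent of the sum, which proves the claim.

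Under $\nu$, a tuple of labels has weight $\prod_j\omega_j(T_j)$ at this leaf. By the AM--GM inequality, the tuples that are not coprime have total weight at most
\[
 \sum_\pi\prod_jp_j(\pi)\le\sum_\pi p(\pi)^k\le\gamma^{k-1}\Phi\le\gamma^{k-1}W=\frac{(100W)^k}{100\,d^{k-1}}\le\frac1{100}.
\]

Expand $\E_\nu\bigotimes_j\lambda_j(y_j)$ as a sum over leaves and tuples of labels. Let $\Gamma$ be the part coming from good leaves and coprime tuples. By the claim, $\Gamma\preceq\E_\mu\bigotimes_j\lambda_j(y_j)$ as well. Both expectations have trace at most one, so the left side of the desired inequality is at most $1-\Tr\Gamma$. Finally,
\[
 \Tr\Gamma\ge\E_\nu\prod_j\Tr\lambda_j(y_j)-\frac1{100}-\frac1{100}
 \ge1-\sum_j\E_y\bigl[1-\Tr\lambda_j(y)\bigr]-\frac1{50}.\qedhere
\]
\end{proof}

\subsection{Quantum Lower Bound}

\begin{theorem}[Quantum Lower Bound for Polynomial Inner Product]\label{thm:lower}
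For all sufficiently large $n$ and all $k\ge2$,
\[
 \Qp(\PIP_{k,n})\ge\frac{q^{1-1/k}\log q}{2\cdot10^4}.
\]
\end{theorem}
\begin{proof}
Suppose first that $k\le\log q$. Fix a protocol in which $P_j$ sends the $m$-qubit state $\rho_j(f_j,g_j,h_j)$, with $m\ge1$. Let $W=11\lceil m/\log q\rceil+1$, and assume for a contradiction that $W\le d^{1-1/k}/100$.

\step{Fixing the Hidden Sum.}
Choose $f_1,\dots,f_k$ independently and uniformly, and let $f=\sum_jf_j$. Since $k\ge2$, the sum $f$ is uniform given any single $f_j$. Apply Proposition~\ref{prop:local} to each encoding $x\mapsto\rho_j(f_j,x)$ and average. We can then fix $f_1,\dots,f_k$ and $W$-local maps $\lambda_1,\dots,\lambda_k$ such that
\begin{equation}\label{eq:close}
 \sum_j\E_y\|\bar\rho_j(y)-\lambda_j(y)\|_1\le\delta:=4kq^{-1/2},
 \quad\text{where }\bar\rho_j(y)=\E_g\,\rho_j\bigl(f_j,g,y+\langle f,g\rangle\bigr).
\end{equation}
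Taking traces gives $\sum_j\E_y[1-\Tr\lambda_j(y)]\le\delta$.

\step{Constructing the Inputs.}
Given $(y_1,\dots,y_k)$, give $P_j$ the input $(f_j,\,g_j,\,y_j+\langle f,g_j\rangle)$, with the $g_j$ independent and uniform. Then~\eqref{eq:identity} holds exactly when $\sum_jy_j=0$, and the referee's average state is $\bigotimes_j\bar\rho_j(y_j)$. Let $\nu$ be given by Lemma~\ref{lem:coordination}. By correctness, the referee accepts with probability at least $2/3$ under $\mu$ and at most $1/3+1/q$ under $\nu$.

\step{Bounding the Referee's Advantage.}
Replace the $\bar\rho_j$ by the $\lambda_j$ one at a time. All factors have trace norm at most one, and both distributions have uniform marginals. So by~\eqref{eq:close}, each of the two acceptance probabilities changes by at most $\delta$. Lemma~\ref{lem:coordination} now gives
\[
 \frac13-\frac1q\le\frac1{50}+3\delta\le\frac1{50}+\frac{12\log q}{\sqrt q},
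\]
which is false for large $q$.

\step{Concluding the Bound.}
Hence $11m/\log q+12>d^{1-1/k}/100\ge q^{1-1/k}/800$. As $q^{1-1/k}\ge\sqrt q$, this implies $m\ge10^{-4}q^{1-1/k}\log q$ for large $q$.

If $k>\log q$, set the inputs of all but $\log q$ players to zero and let the referee prepare their messages. The case already proved gives $m\ge10^{-4}(q/2)\log q$, which suffices.
\end{proof}

Proposition~\ref{prop:upper} and Theorem~\ref{thm:lower}, together with $\Qp\le\Rpriv$, prove Theorem~\ref{thm:main}.

\section{Simulating Short Public-Coin Protocols}\label{sec:simulation}

When the public-coin messages are very short, quantum messages do improve the exponent. The referee can use interference between two halves of the players, so that only one half has to agree on a value of the coin.

\begin{theorem}[Multiparty Simulation]\label{thm:simulation}
Let $F$ be a total or partial Boolean function of $k\ge2$ inputs of $n$ bits, with $\Rpub(F)\le c$. Then
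\[
 \Qp(F)=O\bigl(k^2\,4^c\,n^{1-1/\lceil k/2\rceil}\,(c+\log kn)\bigr).
\]
\end{theorem}
\begin{proof}
Include the players' private coins in the public coin. By a Chernoff bound and a union bound over the inputs~\cite{newman91}, there are $R=O(kn)$ coin values on which the average acceptance probability is at least $0.6$ for every positive input and at most $0.4$ for every negative one. Let $M_j(r)\in\{0,1\}^c$ be the message of $P_j$ on the $r$-th value. Let $A(M)\in[0,1]$ be the referee's acceptance probability on a tuple $M$ of messages. It suffices to estimate $p=\E_rA(M(r))$ with error less than $0.1$.

Put $u=\lceil k/2\rceil$ and $\alpha=(500\cdot2^{(c+1)k}/R)^{1/u}$. Then $1/R\le\alpha=O(4^cR^{-1/u})$. If $\alpha>1/2$, the players send all $R$ messages, at a cost of $cR\le2c\alpha R$, which is within the bound. So assume $\alpha\le1/2$.

\step{The Messages.}
Let $\ket\varnothing$ be an extra basis state. Player $P_j$ prepares
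\[
 \bigotimes_{r=1}^R\Bigl(\sqrt{1-\alpha}\,\ket\varnothing+\sqrt\alpha\,\ket{M_j(r)}\Bigr).
\]

\step{The Measurement.}
Split a tuple of messages as $M=(M',M'')$, with $k-u$ and $u$ entries respectively. On the $k$ registers with index $r$, the referee measures the observable $O=L+L^\dagger$, where
\[
 L=\sum_MA(M)\,\ket{M',\varnothing^{u}}\bra{\varnothing^{k-u},M''}.
\]
Its mean is $2(\alpha(1-\alpha))^{k/2}A(M(r))$. The domain and range of $L$ are orthogonal, so $\|O\|=\|L\|\le2^{ck/2}$. Moreover, $O$ is supported on basis states in which one of the two groups has no empty register. These have total probability at most $2\alpha^{k-u}$. The second moment of $O$ is therefore at most $2^{ck+1}\alpha^{k-u}$.

The $R$ outcomes are independent. Their average, divided by $2(\alpha(1-\alpha))^{k/2}$, has mean $p$ and variance at most
\[
 \frac{2^{ck}}{2R\,\alpha^u(1-\alpha)^k}\le\frac1{1000}.
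\]
By Chebyshev's inequality, comparing it with $1/2$ gives the right answer with probability at least $0.9$.

\step{Compression.}
Each player actually sends the normalized projection of its state onto the basis states with at most $\ell=10^4k\alpha R$ nonempty registers. By Markov's inequality, each projection discards weight at most $10^{-4}/k$. So the success probability changes by at most $0.01$. The projected state lies in a fixed space of dimension at most $(2^cR+1)^\ell$, and can be sent with $O(k\alpha R(c+\log R))$ qubits.
\end{proof}

\begin{corollary}
Fix $k\ge2$. Every family of Boolean functions with $\Qp=n^{1-1/k-o(1)}$ has $\Rpub=\Omega(\log n)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:simulation} and note that $1/\lceil k/2\rceil>1/k$.
\end{proof}

\section{Bounded-Error Index Coordination}\label{sec:ic}

In the relation $\IC_{k,n}$ of~\cite{mrv26}, player $P_j$ holds $x_j\in\{0,1\}^n$, and $P_k$ also holds a set $S\subseteq[n]$ of size $n/2$. The referee must name some $i\in S$ together with the $i$-th bits of all $k$ strings. The case $k=2$ is the relation of~\cite{gkrw06}. Like that paper we pass to purifications, but we keep track of fidelity instead of trace distance. Write
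\[
 \beta(k,u)=2^{-k}\sum_{i<u}\binom ki.
\]

\begin{lemma}[Identification on $k$ Registers]\label{lem:identification}
For $j\in[k]$, let $\alpha_j^0,\alpha_j^1$ be states and put $a_j=1-\bigl\|\sqrt{\alpha_j^0}\sqrt{\alpha_j^1}\bigr\|_1$. Let $b\in\{0,1\}^k$ be uniform. Suppose a measurement of $\bigotimes_j\alpha_j^{b_j}$ outputs a guess for $b$ with probability $p$, and a correct guess with probability $p'$. Then, for $1\le u\le k$,
\[
 \sqrt{p'}\le\sqrt{\beta(k,u)\,p}+\Bigl(\sum_{J\subseteq[k],\,|J|=u}\ \prod_{j\in J}a_j\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
By Uhlmann's theorem, we may replace $\alpha_j^{b_j}$ by the pure state $\sqrt{1-a_j/2}\,\ket0+(-1)^{b_j}\sqrt{a_j/2}\,\ket1$. Write the product state as $\psi_b=\psi_b^-+\psi_b^+$, where $\psi_b^-$ is its component on basis strings of weight less than $u$. By a union bound, $\|\psi_b^+\|^2$ is at most the sum over $J$ in the statement.

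Refine the guessing outcomes into rank-one effects $\ket e\bra e$, and let $b_e$ be the guess for $e$. Then $p'=2^{-k}\sum_e|\langle e,\psi_{b_e}\rangle|^2$. The function $b\mapsto\langle e,\psi_b^-\rangle$ is the part of $b\mapsto\langle e,\psi_b\rangle$ of Fourier degree less than $u$, which involves $2^k\beta(k,u)$ characters. Cauchy--Schwarz and Parseval give
\[
 2^{-k}\sum_e|\langle e,\psi^-_{b_e}\rangle|^2\le\beta(k,u)\sum_e\E_b|\langle e,\psi_b\rangle|^2=\beta(k,u)\,p.
\]
Also $2^{-k}\sum_e|\langle e,\psi^+_{b_e}\rangle|^2\le\E_b\sum_e|\langle e,\psi_b^+\rangle|^2\le\E_b\|\psi_b^+\|^2$. The triangle inequality in $\ell_2$ finishes the proof.
\end{proof}

\begin{theorem}[Bounded-Error Lower Bound]\label{thm:ic}
Fix $2\le u\le k$ and $\varepsilon<1-\beta(k,u)$. Every quantum SMP protocol for $\IC_{k,n}$ with error at most $\varepsilon$, and without shared randomness or entanglement, has maximum message length $\Omega(n^{1-1/u})$. The constant depends on $k$ and $\varepsilon$.
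\end{theorem}
\begin{proof}
Let the $x_j$ be independent and uniform, and let the messages have $m$ qubits. Let $a_{j,i}$ be the quantity of Lemma~\ref{lem:identification} for the two average messages of $P_j$ conditioned on its $i$-th bit. For $j=k$ this is defined once $S$ is fixed.

We use two standard facts. Some measurement attains the fidelity of two states~\cite{fc95}. Also, the mutual information between a uniform bit and a sample from $P_0$ or $P_1$, selected by that bit, is at least $1-\sum_z\sqrt{P_0(z)P_1(z)}$~\cite{bjks04}. So $a_{j,i}$ is at most the mutual information between the $i$-th bit and the message. As the bits are independent, the chain rule and Holevo's bound give $\sum_ia_{j,i}\le m$.

Fix a set $S$ of $n/2$ coordinates on which $\sum_{j<k}a_{j,i}\le2km/n$. A set $J$ of size $u$ has at least $u-1$ elements other than $k$, so
\[
 \sum_{i\in S}\ \sum_{|J|=u}\ \prod_{j\in J}a_{j,i}\le\sum_{i\in S}\Bigl(\sum_{j\le k}a_{j,i}\Bigr)\Bigl(\frac{2km}n\Bigr)^{u-1}\le km\Bigl(\frac{2km}n\Bigr)^{u-1}.
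\]
For each $i\in S$, apply Lemma~\ref{lem:identification} to the referee's outputs with index $i$. The resulting probabilities satisfy $\sum_ip_i\le1$ and $\sum_ip_i'\ge1-\varepsilon$. The triangle inequality in $\ell_2$ yields
\[
 \sqrt{1-\varepsilon}\le\sqrt{\beta(k,u)}+\bigl(km\,(2km/n)^{u-1}\bigr)^{1/2}.
\]
Since $1-\varepsilon>\beta(k,u)$, we get $m^u=\Omega(n^{u-1})$.
\end{proof}

For $0<\varepsilon<2^{-k}$ we may take $u=k$, which matches the $O(n^{1-1/k})$ private-coin protocol of~\cite{mrv26}. In particular, the relation of~\cite{gkrw06} has complexity $\Theta(\sqrt n)$ for every fixed error in $(0,1/4)$. For $\varepsilon<1/8$ and any $k\ge2$ we may take $u=\lceil k/2\rceil+1$, since then $1-\beta(k,u)\ge1/8$. This rules out, in that range of errors, the $O(n^{(k-1)/(k+1)})$ protocol asked about in~\cite{mrv26}.

\section{Conclusion and Open Problems}

For protocols of logarithmic cost, the worst-case price of removing shared randomness is $n^{1-1/k}$ up to logarithmic factors. This exponent is the same for classical and quantum messages, and it is the same for total functions, promise functions, and relations. For Boolean functions of constant public-coin cost, quantum messages lower it to at most $1-1/\lceil k/2\rceil$.

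\step{Constant Public-Coin Cost.}
For fixed even $k$, Theorem~\ref{thm:simulation} and~\cite{giw13} determine the worst-case exponent for promise functions of constant cost. Our lower bound for total functions needs a field of polynomial size and does not cover this regime.

\begin{open}
For fixed $k\ge3$, is there a total function of constant public-coin cost whose quantum complexity is $n^{1-1/\lceil k/2\rceil-o(1)}$?
\end{open}

\step{Larger Errors for Index Coordination.}
The exponent in Theorem~\ref{thm:ic} decreases in steps as the error grows, and we have a matching protocol only for the first step.

\begin{open}
What is the quantum complexity of $\IC_{k,n}$ for fixed $k$ and $2^{-k}\le\varepsilon<1/2$?
\end{open}

\appendix
\section{Proof of Lemma~\ref{lem:forms}}\label{app:forms}

(i) Put $N=2d-r$. For $0\le i\le N$, let $K_i=\{u\in\cP_i:a(u\cP_{N-i})=0\}$. The rank of the pairing $(u,v)\mapsto a(uv)$ on $\cP_i\times\cP_{N-i}$ is $\kappa(i)=i+1-\dim K_i$, and clearly $\kappa(i)=\kappa(N-i)$.

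Let $1\le i<N$. We have $sK_i+tK_i\subseteq K_{i+1}$. An element of $sK_i\cap tK_i$ has the form $stu$ with $su,tu\in K_i$. Since $s\cP_{N-i}+t\cP_{N-i}=\cP_{N-i+1}$, this forces $u\in K_{i-1}$. Hence $\dim K_{i+1}\ge2\dim K_i-\dim K_{i-1}$, that is, $\kappa$ is concave.

We have $j\le d-r\le N-j$, so concavity and symmetry give $\kappa(j)\le\kappa(d-r)=j$. Thus $\dim K_j\ge1$, and any nonzero $E\in K_j$ will do.

\smallskip
(ii) Suppose $j\le d-r$. By (i), a functional of rank $j$ vanishes on one of at most $2q^j$ subspaces of codimension $j$. This leaves at most $2q^{2j}\le q^{3j}$ possibilities. The only other possible rank is $j=d-r+1$. In that case $r\le j$, and the total number of functionals is $q^{2d-r+1}=q^{2j+r-1}\le q^{3j}$.

\smallskip
(iii) Let $D,D'$ be divisors of degree at most $N/2$. The multiples of $D$ and the multiples of $D'$ in $\cP_N$ intersect in the multiples of $\lcm(D,D')$. Their sum therefore has codimension $\deg D+\deg D'-\deg\lcm(D,D')=\deg\gcd(D,D')$. It is contained in the space of multiples of $\gcd(D,D')$, so it equals that space. Induction on $k$ completes the proof. \qed

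\end{document}
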